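\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{definition}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Nb}{\overline{N}}

\title{A spread Bollob\'as--Eldridge--Catlin theorem with an application to random subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Delta$ be fixed and $n$ large. We show that if an $n$-vertex graph $G$ has minimum degree at least $(\Delta n-1)/(\Delta+1)$, then every $n$-vertex graph $H$ of maximum degree at most $\Delta$ has an $O(1/n)$-vertex-spread random embedding into $G$. This is a spread form of the Bollob\'as--Eldridge--Catlin conjecture for bounded degrees, under the exact degree condition. We also prove the conjecture of Allen, B\"ottcher, Kohayakawa and Neve that the extension threshold equals $\Delta/(\Delta+1)$. The embedding comes from a random greedy algorithm, as in the spread blow-up lemma of Nenadov and Pham, steered by weights supplied by Brouwer's fixed point theorem. As an application, $H$ survives in a random subgraph of $G$ down to the threshold for a $K_{\Delta+1}$-factor in $G(n,p)$.
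\end{abstract}

\section{Introduction}

An \emph{embedding} $\phi\colon H\hookrightarrow G$ is an injection from $V(H)$ to $V(G)$ which sends edges to edges. Suppose that both graphs have $n$ vertices and that $H$ has maximum degree at most $\Delta$. Bollob\'as and Eldridge \cite{BE}, and independently Catlin \cite{Catlin}, conjectured in the 1970s that an embedding exists whenever
\begin{equation}\label{eq:BEC}
    \delta(G)\ge \frac{\Delta n-1}{\Delta+1}.
\end{equation}
A slightly unbalanced complete $(\Delta+1)$-partite graph has no $K_{\Delta+1}$-factor, so this bound cannot be lowered in general.

When $H$ is a $K_{\Delta+1}$-factor, the conjecture is the Hajnal--Szemer\'edi theorem \cite{HS}. It was proved for $\Delta=2$ by Aigner and Brandt \cite{AB} (see also \cite{AF}). For large $n$ it was proved for $\Delta=3$ by Csaba, Shokoufandeh and Szemer\'edi \cite{CSS}, and for bipartite $H$ by Csaba \cite{Csaba}. For general $H$, Sauer and Spencer \cite{SS} showed that minimum degree $(1-1/(2\Delta))n$ is enough, and Kaul, Kostochka and Yu \cite{KKY} improved the constant for large degrees. An asymptotic version was announced by Kun, but we know of no published proof.

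Following Krivelevich, Lee and Sudakov \cite{KLS}, a minimum degree theorem is called \emph{robust} if the spanning subgraph can still be found in $G_p$, the graph obtained by keeping each edge of $G$ independently with probability $p$. The Hajnal--Szemer\'edi theorem is robust, as shown by Allen et al.\ \cite{ABC} for triangles and by Pham, Sah, Sawhney and Simkin \cite{PSSS} for all cliques. Allen, B\"ottcher, Kohayakawa and Neve \cite{ABKN} proved a robust theorem for all $H$ of maximum degree $\Delta$, assuming $\delta(G)\ge(1-1/(2\Delta)+\gamma)n$. The usual route to such results is the following notion from \cite{PSSS}.

\begin{definition}
A random injection $\phi\colon X\to Y$ is \emph{$q$-vertex-spread} if
$$
    \Pr[\phi(x_1)=y_1,\ldots,\phi(x_k)=y_k]\le q^k
$$
for every $k$, all distinct $x_1,\ldots,x_k\in X$ and all $y_1,\ldots,y_k\in Y$.
\end{definition}

Our main result gives such an embedding under the exact condition \eqref{eq:BEC}.

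\begin{thm}[Spread Bollob\'as--Eldridge--Catlin theorem]\label{thm:main}
For every $\Delta\ge2$ there exist $C$ and $n_0$ with the following property. If $G$ and $H$ are graphs on $n\ge n_0$ vertices, $G$ satisfies \eqref{eq:BEC}, and $H$ has maximum degree at most $\Delta$, then there is a $(C/n)$-vertex-spread random embedding of $H$ into $G$.
\end{thm}

In particular the conjecture holds for $n\ge n_0(\Delta)$, and there are at least $(n/C)^n$ embeddings.

The theorem of \cite{ABKN} is proved in terms of an \emph{extension threshold} $\delta_{\mathrm e}(\Delta)$. This is the relative minimum degree above which every embedding of a small linear part of $H$ extends to all of $H$. It is shown there that $\delta_{\mathrm e}(\Delta)\le1-1/(2\Delta)$, and conjectured that $\delta_{\mathrm e}(\Delta)=\Delta/(\Delta+1)$. We prove this conjecture.

\begin{thm}\label{thm:ext}
For every $\Delta\ge2$ and $\gamma>0$ there exist $\eta>0$, $C$ and $n_0$ with the following property. Let $G$ and $H$ be graphs on $n\ge n_0$ vertices, where $\delta(G)\ge(\Delta/(\Delta+1)+\gamma)n$ and $H$ has maximum degree at most $\Delta$. If $S_0\subseteq V(H)$ and $|S_0|\le\eta n$, then every embedding of $H[S_0]$ into $G$ extends to a random embedding of $H$ which is $(C/n)$-vertex-spread on $V(H)\setminus S_0$.
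\end{thm}

The same authors \cite{ABKN2} recently obtained the lower bound $1-\delta_{\mathrm e}(\Delta)$ on the local resilience of $G(n,p)$ for containing bounded degree spanning graphs with enough vertices outside triangles. Theorem~\ref{thm:ext} raises the resulting constant from $1/(2\Delta)$ to $1/(\Delta+1)$.

We take our strategy from the spread blow-up lemma of Nenadov and Pham \cite{NP}. Most of $H$ is embedded by a random greedy algorithm with linearly many options at each step, which makes the outcome spread, and the rest is placed by a separate spread completion. A blow-up lemma, however, must be handed a balanced assignment of $V(H)$ to clusters, and finding one is the main difficulty when $H$ is an expander. We therefore run the algorithm directly in $G$, and balance it by putting weights on the vertices of $G$. In a random order of $V(H)$, the number of earlier neighbours of a vertex is uniformly distributed, as in the proof of the Caro--Wei bound (see \cite{AKS}). This gives a Hall-type condition, from which Brouwer's theorem produces weights under which almost all of $G$ is used. The completion uses reservoir switchings in the style of B\"ottcher, Montgomery, Parczyk and Person \cite{BMPP}. When $H$ is very close to a $K_{\Delta+1}$-factor, we instead start from the spread clique factors of \cite{PSSS}.

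Combining Theorem~\ref{thm:main} with the fractional Kahn--Kalai theorem \cite{FKNP} gives a robust version of the conjecture. For a graph $H$ with at least one edge, let $m_1(H)$ be the maximum of $e(H')/(v(H')-1)$ over subgraphs $H'$ with at least two vertices.

\begin{thm}\label{thm:robust}
For every $\Delta\ge2$ there exists $C$ such that, for $G$ and $H$ as in Theorem~\ref{thm:main}, the graph $G_p$ contains $H$ with high probability if
\begin{enumerate}[(i)]
    \item $p\ge Cn^{-2/(\Delta+1)}(\log n)^{2/(\Delta(\Delta+1))}$, or
    \item $p\ge Cn^{-1/m_1(H)}\log n$.
\end{enumerate}
\end{thm}

The bound in (i) is optimal up to the value of $C$, since it is the threshold for a $K_{\Delta+1}$-factor in $G(n,p)$ \cite{JKV}. Part (i) contains both the robust Hajnal--Szemer\'edi theorem and the case $G=K_n$, which was proved in \cite{FKNP}. Part (ii) is the conclusion of \cite{ABKN}, now under the optimal degree condition. All our results need $n$ to be large in terms of $\Delta$, and we do not settle the Bollob\'as--Eldridge--Catlin conjecture for the remaining values of $n$.

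\section{Proof of the spread embedding lemma}\label{sec:algo}

From now on $r=\Delta+1$, and we call the vertices of $G$ \emph{hosts}. For a host $v$ let $\Nb(v)=V(G)\setminus N_G(v)$. Note that $v\in\Nb(v)$, and that \eqref{eq:BEC} says $|\Nb(v)|\le(n+1)/r$ for all $v$. For a set $W$ of hosts, $N^*(W)$ is its common neighbourhood, with $N^*(\emptyset)=V(G)$. A vertex of $H$ is \emph{flexible} if it has degree $\Delta$ and has two non-adjacent neighbours.

\begin{lem}\label{lem:spread}
Let $\Delta\ge2$ and $\eps>0$. For every sufficiently small $\gamma>0$ there exist $\eta>0$, $C$ and $n_0$ with the following property. Let $G$ and $H$ be graphs on $n\ge n_0$ vertices, where $H$ has maximum degree at most $\Delta$ and $|\Nb(v)|\le\beta n$ for every host $v$. Suppose that
\begin{enumerate}[(a)]
    \item $\beta=1/r-\gamma$, or
    \item $\beta=1/r+\gamma$ and $H$ has at least $\eps n$ flexible vertices.
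\end{enumerate}
If $|S_0|\le\eta n$, then every embedding of $H[S_0]$ into $G$ extends to a random embedding of $H$ which is $(C/n)$-vertex-spread on $V(H)\setminus S_0$.
\end{lem}

Case (a) is Theorem~\ref{thm:ext}. Case (b) will give Theorem~\ref{thm:main} unless $H$ is close to a $K_r$-factor.

\subsection{Preliminaries}

We use two simple facts without comment. A uniformly random bijection between sets of size $t$ is $(e/t)$-vertex-spread. Conditioning on an event of probability at least $1/2$ at most doubles the spread parameter. The next lemma shows that random switchings also preserve spreadness.

\begin{lem}\label{lem:switch}
Let $\psi$ be a $q$-vertex-spread random injection defined on a set $X$ with $|X|\le n$. Once $\psi$ is revealed, fix a list $y_1,\ldots,y_t\in X$. Then choose $x_1,\ldots,x_t\in X$ one at a time, so that all $2t$ elements are distinct and, given the past, each $x_i$ takes any particular value with probability at most $B/n$. Let $\phi$ be obtained from $\psi$ by exchanging the images of $x_i$ and $y_i$ for every $i$. Then $\phi$ is $(1+B)q$-vertex-spread.
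\end{lem}
\begin{proof}
Write $\phi=\psi\circ\pi$, where $\pi$ is the product of the transpositions $(x_i\,y_i)$. Fix distinct $z_1,\ldots,z_k\in X$ and targets $u_1,\ldots,u_k$, and let $(z_1',\ldots,z_k')$ be a possible value of $(\pi(z_1),\ldots,\pi(z_k))$. The pairs $\{z_l,z_l'\}$ with $z_l\ne z_l'$ form a matching, with $j$ edges say. This matching determines the sequence $(z_l')$, so at most $\binom kj n^j$ sequences correspond to a given $j$.

The probability that $\psi(z_l')=u_l$ for all $l$ is at most $q^k$. Given $\psi$ and the list, each edge of the matching must contain some $y_i$, and $x_i$ must be its other end. This has probability at most $(B/n)^j$. Hence
$$
    \Pr[\phi(z_l)=u_l\text{ for all }l]\le\sum_{j}\binom kj n^j(B/n)^jq^k=\big((1+B)q\big)^k. \qedhere
$$
\end{proof}

The order in which we embed $H$ comes from an acyclic orientation. In such an orientation, a \emph{cherry} is a triple $(x,y,y')$ in which $y$ and $y'$ are distinct sources, both adjacent to $x$. Its \emph{type} is the in-degree of $x$.

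\begin{lem}\label{lem:orient}
Let $\Delta\ge2$, $\eps>0$ and $\rho=\eps/(4r^2(3r)!)$. For every $\eta\in(0,1)$ there exists $M$ such that, for large $n$, every $n$-vertex graph $H$ of maximum degree at most $\Delta$ has an acyclic orientation with the following properties.
\begin{enumerate}[(O1)]
    \item\label{O1} From each vertex, at most $M$ vertices (including itself) can be reached by directed paths.
    \item\label{O2} For $1\le s\le\Delta$, the set $L_s$ of vertices of in-degree less than $s$ has size at least $(s/r-\eta)n$.
    \item\label{O3} If $H$ has at least $\eps n$ flexible vertices, then there is a family of vertex-disjoint cherries containing at least $\rho n$ cherries of each type $s\in\{2,\ldots,\Delta\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a proper $r$-colouring $\chi$ of $H$, and let $T=\lceil18r^2/\eta\rceil$. Give the vertices independent uniform labels $\tau(x)\in[T]$, and direct each edge towards the end with the lexicographically larger pair $(\tau,\chi)$. A directed path has at most $Tr$ vertices, so \ref{O1} holds with $M=r^{Tr}$.

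With probability at least $1-r^2/T$, the labels on $x$ and its neighbours are distinct. Given this, the in-degree of $x$ is uniform on $\{0,\ldots,\deg(x)\}$. Thus $\E|L_s|\ge(s/r-\eta/2)n$.

For \ref{O3}, choose at least $\eps n/r^2$ flexible vertices at pairwise distance at least $3$. For each such vertex $x$ fix non-adjacent neighbours $y,y'$. The resulting triples are disjoint. The closed neighbourhoods of $x,y,y'$ together have at most $3r$ vertices, whose labels are distinct with probability at least $1/2$. Suppose that in the order of these labels $y$ and $y'$ come first, followed by $s-2$ other neighbours of $x$, and then by $x$. Then $(x,y,y')$ is a cherry of type $s$. So the expected number of our triples which become cherries of type $s$ is at least $2\rho n$.

Changing one label changes each of these counts by at most $r$. By the bounded differences inequality, \ref{O2} and \ref{O3} hold with high probability.
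\end{proof}

\subsection{Algorithm}

\paragraph{Pre-processing.} Let $\rho$ be as in Lemma~\ref{lem:orient}. Choose constants from right to left so that
$$
    1/n\ll\xi\ll\eta\ll\gamma\ll\rho,\ \eps,\ 1/r,
$$
and put
$$
    b=16/\xi^4,\qquad J=\lceil4/\xi^2\rceil,\qquad \Lambda=b^J.
$$
Fix an orientation of $H$ and a family of cherries as in Lemma~\ref{lem:orient}. Choose greedily a set $R$ of $\lfloor\eta n\rfloor$ vertices of $H$, called \emph{centres}, at distance at least $4$ from each other and at least $3$ from $S_0$. In case (b) take all centres to be flexible. A centre together with its neighbours is a \emph{star}. The stars are disjoint, and no edge joins a star to another star or to $S_0$. Let $S$ be the union of $S_0$ and the stars, and let $S^+=S\cup N_H(S)$. Then
$$
    |S|\le2r\eta n\qquad\text{and}\qquad|S^+|\le2r^2\eta n.
$$
Since $|N^*(W)|\ge(1-|W|\beta)n$, we have
\begin{equation}\label{eq:common}
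    |N^*(W)|\ge\gamma n+|S|\quad\text{if }|W|\le\Delta,\text{ and in case (a) also if }|W|=r.
\end{equation}The algorithm starts with the given embedding $\phi$ of $H[S_0]$. At any moment, $F$ denotes the set of unused hosts. When the turn of a vertex $x$ comes, we let $\Gamma(x)=N^*(W)$, where $W$ is the set of images of the neighbours of $x$ embedded so far. Note that $\Gamma(x)$ may contain used hosts.

\paragraph{Phase I: Embed the stars.} Treat the stars one by one, each starting with its centre. In case (b), end with a neighbour of the centre which is non-adjacent to some other neighbour of the centre. Map each vertex $x$ to a uniformly random element of $\Gamma(x)\cap F$.

Given a host $v$ and a set $W$ of at most $\Delta$ hosts, a centre $x$ \emph{absorbs} $(W,v)$ if
$$
    \phi(x)\in N^*(W)\qquad\text{and}\qquad\phi(N_H(x))\subseteq N_G(v).
$$
Phase I \emph{succeeds} if every such pair is absorbed by at least $\gamma^r\eta n/2$ centres. We condition on success.

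\paragraph{Phase II: Embed almost everything else.} Let $X=V(H)\setminus S$ and $V'=V(G)\setminus\phi(S)$, so that $|X|=|V'|$. Order $X$ so that all edges inside $X$ point forwards, and so that $y$ and $y'$ are consecutive for every cherry $(x,y,y')$ of our family which lies in $X$. This is possible because such $y$ and $y'$ are sources.

This phase depends on a weight vector $\lambda\in[0,\Lambda]^{V'}$, which will be chosen in Claim~\ref{claim:weights} according to the outcome of Phase I. We write $\lambda(U)=\sum_{v\in U}\lambda_v$. Go through $X$ in order. Map the current vertex $x$ to $v\in\Gamma(x)\cap F$ with probability
\begin{equation}\label{eq:rule}
    \frac{\lambda_v}{n+\lambda(\Gamma(x)\cap F)},
\end{equation}
and with the remaining probability \emph{skip} $x$, leaving it unembedded.

Let $F^*$ be the set of hosts which are unused at the end, so that exactly $|F^*|$ vertices were skipped. Phase II \emph{succeeds} if $|F^*|\le4\xi n$. Again we condition on success.

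\paragraph{Phase III: Complete the embedding.} Erase the images of further vertices of $X$, by any fixed rule, until the set $Y$ of unembedded vertices has size exactly $\lceil4\xi n\rceil$. Map $Y$ to the unused hosts by a uniformly random bijection. Call the resulting bijection $\psi\colon V(H)\to V(G)$.

Now go through the vertices $y\in Y$ in some order. Let $W$ be the set of current images of those neighbours of $y$ which lie outside $Y$ or have already been treated. Among the centres which have not yet been picked and which absorb $(W,\psi(y))$, pick one uniformly at random, and exchange its image with that of $y$. Output the final map.

\subsection{Proof of correctness and vertex-spread}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
We go through the three phases. Most of the work is in Phase II.

\paragraph{Phase I.} By \eqref{eq:common}, every step has at least $\gamma n$ options. Fix $(W,v)$, and condition on everything that happened before a given star. For its centre $x$ to absorb $(W,v)$, we need $x$ to land in $N^*(W)$, and each neighbour $y$ of $x$ to land in $\Gamma(y)\cap N_G(v)$. Each of these targets is the common neighbourhood of at most $r$ hosts. In case (b) it is the common neighbourhood of at most $\Delta$ hosts, by our choice of the last neighbour. By \eqref{eq:common}, each target is hit with conditional probability at least $\gamma$.

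Hence the number of centres absorbing $(W,v)$ stochastically dominates $\mathrm{Bin}(|R|,\gamma^r)$. By Chernoff's inequality and a union bound, Phase I succeeds with high probability.

\paragraph{Phase II.} Fix the outcome of Phase I. Probabilities in the next three claims refer to Phase II before conditioning on its success. The rule \eqref{eq:rule} samples proportionally to weight from $\Gamma(x)\cap F$ together with one extra outcome of weight $n$. It follows that
\begin{equation}\label{eq:TV}
    \parbox{0.8\textwidth}{if the set $\Gamma(x)\cap F$ is changed in $j$ elements, then the law of the outcome changes by at most $j\Lambda/n$ in total variation.}
\end{equation}

\begin{claim}\label{claim:conc}
For every $\lambda$ and every fixed $U\subseteq V'$,
$$
    \Pr\big[\,|F^*\cap U|<\E|F^*\cap U|-n^{2/3}\,\big]\le\exp(-\Omega(n^{1/3})).
$$
\end{claim}
\begin{proof}
Consider two runs which agree before the turn of a vertex $z$ and have different outcomes at $z$. We couple their continuations while maintaining a set $D$ of marked vertices. Initially $D$ consists of the vertices reachable from $z$ by directed paths. At all times $D$ will be closed under taking out-neighbours, and every unmarked vertex treated so far will have the same outcome in both runs. In particular, the two sets of unused hosts differ in at most $2|D|$ elements.

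If the current vertex $x$ is marked, couple its outcomes arbitrarily. Otherwise its in-neighbours are unmarked, so $\Gamma(x)$ is the same in both runs. By \eqref{eq:TV}, we can make the two outcomes agree except with probability at most $2\Lambda|D|/n$. If they disagree, mark all vertices reachable from $x$. By \ref{O1}, the expected final size of $D$ is at most
$$
    M(1+2\Lambda M/n)^n\le Me^{2\Lambda M}.
$$
So the Doob martingale of $|F^*\cap U|$ has increments at most $2Me^{2\Lambda M}$, a constant. Azuma's inequality now gives the claim.
\end{proof}

For $A\subseteq V'$, call $x\in X$ \emph{$A$-good} if $|\Gamma(x)\cap A|\ge\xi n$. The next claim plays the role of Hall's condition. It is important that it holds for all weights.

\begin{claim}\label{claim:hall}
For every $\lambda$ and every $A\subseteq V'$ with $|A|\ge\xi n$, the expected number of $A$-good vertices is at least $|A|$.
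\end{claim}
\begin{proof}
Let $a=|A|/n$, and let $s$ be the least positive integer with $a-s\beta<\xi$. A vertex with fewer than $s$ embedded neighbours at its turn is $A$-good. If $s>\Delta$, then all of $X$ is $A$-good and we are done. So let $s\le\Delta$. Every vertex of $L_s\setminus S^+$ is $A$-good, and by \ref{O2},
\begin{equation}\label{eq:base}
    |L_s\setminus S^+|\ge(s/r-3r^2\eta)n.
\end{equation}
This suffices if $a\le s/r-\gamma/2$. In case (a) that inequality always holds, because $a<s\beta+\xi$. We may therefore assume that we are in case (b) and that
$$
    s/r-\gamma<a<s/r+r\gamma.
$$
It is now enough to find $(s/r+r\gamma)n$ vertices which are $A$-good, in expectation.

\emph{Suppose that $s\ge2$.} At least $\rho n/2$ of our cherries of type $s$ avoid $S^+$. Let $(x,y,y')$ be one of them, and condition on the process up to the turn of $y$. Say that a vertex \emph{blocks} a host $v$ if it is mapped into $\Nb(v)$, and let $P(v)$ be the probability that $y$ blocks $v$. A vertex blocks at most $\beta n$ hosts, so the average of $P(v)$ over $v\in V(G)$ is at most $\beta$.

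The vertices $y$ and $y'$ are consecutive, and $\Gamma(y)=\Gamma(y')=V(G)$. So by \eqref{eq:TV}, whatever happens to $y$, the vertex $y'$ blocks $v$ with probability at most $P(v)+\Lambda/n$. Hence $v$ is blocked by neither with probability at least $(1-P(v))^2-\Lambda/n$. By convexity, the expected proportion of hosts blocked by $y$ or $y'$ is at most $2\beta-\beta^2+\Lambda/n$. By Markov's inequality, this proportion is at most $2\beta-\beta^2/2$ with probability at least $\beta/4$. In that event, as $x$ has only $s-2$ other in-neighbours,
$$
    |\Gamma(x)\cap A|\ge(a-s\beta+\beta^2/2)n\ge(\beta^2/2-r\gamma)n\ge\xi n.
$$
Since $x\notin L_s$, the cherries contribute at least $\rho\beta n/8$ further $A$-good vertices in expectation. Together with \eqref{eq:base} this is enough, because $\eta\ll\gamma\ll\rho,1/r$.

\emph{Suppose that $s=1$.} If $|L_1|\ge(1/r+\rho/2)n$, then $L_1\setminus S^+$ is already large enough. Assume otherwise. Fix any outcome of Phase II and any $v\in A$, and let $Z$ be the set of vertices mapped into $\Nb(v)$. Then $|Z|\le\beta n$.

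Let $g$ be the number of our cherries $(x,y,y')$ with $y,y'\in Z$. Each of the other cherries contains a source outside $Z$, so $|Z\cap L_1|\le|L_1|-\rho n+g$. Vertices outside $L_1$ have out-degree at most $\Delta-1$, and at least $g$ vertices have two in-neighbours in $Z$. So the set $N^+(Z)$ of out-neighbours of $Z$ satisfies
$$
    |N^+(Z)|\le(\Delta-1)|Z|+|Z\cap L_1|-g\le(\Delta-1)\beta n+|L_1|-\rho n\le(\Delta/r+r\gamma-\rho/2)n.
$$
We have $v\in\Gamma(x)$ for every $x\notin S^+\cup N^+(Z)$, and thus for at least $(1/r+\rho/3)n$ vertices $x\in X$. Summing over $v\in A$ gives
$$
    \sum_{x\in X}|\Gamma(x)\cap A|\ge(1/r+\rho/3)n|A|.
$$
Vertices which are not $A$-good contribute at most $\xi n^2$ in total, and each other vertex contributes at most $|A|$. As $a>1/(2r)$, at least $(1/r+\rho/3-2r\xi)n\ge(1/r+r\gamma)n$ vertices are $A$-good.
\end{proof}

\begin{claim}\label{claim:weights}
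There exists $\lambda\in[0,\Lambda]^{V'}$ for which $\E|F^*|\le2\xi n$.
\end{claim}
\begin{proof}
Let $f_v(\lambda)=\Pr[v\in F^*]$. This is a continuous function of $\lambda$. By Brouwer's theorem, the map
$$
    \lambda\mapsto\Big(\min\big\{\Lambda,\max\{0,\lambda_v+f_v(\lambda)-\xi\}\big\}\Big)_{v\in V'}
$$
from $[0,\Lambda]^{V'}$ to itself has a fixed point, which we call $\lambda$. If $f_v(\lambda)<\xi$ then $\lambda_v=0$, which is impossible because a host of weight zero is never used. If $f_v(\lambda)>\xi$ then $\lambda_v=\Lambda$. Therefore
\begin{equation}\label{eq:fixed}
    f_v(\lambda)\ge\xi\text{ for all }v\in V',\text{ with equality unless }\lambda_v=\Lambda.
\end{equation}
It remains to show that at most $\xi n$ hosts have weight $\Lambda$. Suppose that this is false.

Let $A_j=\{v\in V':\lambda_v\ge b^j\}$ for $0\le j\le J$. There is some $j\ge1$ with $|A_{j-1}\setminus A_j|\le n/J\le\xi^2n/4$. Put $A=A_j$, and note that $|A|\ge|A_J|>\xi n$. By \eqref{eq:fixed}, Claim~\ref{claim:conc} and a union bound, with probability $1-o(1)$ every set $W$ of at most $\Delta$ hosts satisfies
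$$
    |F^*\cap A\cap N^*(W)|\ge\xi|A\cap N^*(W)|-n^{2/3}.
$$
Since $F\supseteq F^*$ at all times, in this event every $A$-good vertex $x$ satisfies
\begin{equation}\label{eq:rich}
    |\Gamma(x)\cap F\cap A|\ge\xi^2n/2
\end{equation}
at its turn. Given any history for which \eqref{eq:rich} holds, the probability that $x$ is skipped or is mapped outside $A_{j-1}$ is at most
$$
    \frac{n+b^{j-1}n}{b^j\xi^2n/2}\le\frac4{b\xi^2}=\frac{\xi^2}4.
$$
By \eqref{eq:fixed}, the expected number of vertices mapped into $A_{j-1}$ is at most $(1-\xi)|A_{j-1}|$. So the expected number of $A$-good vertices is at most
$$
    (1-\xi)|A_{j-1}|+\xi^2n/4+o(n)\le(1-\xi)|A|+\xi^2n/2+o(n)<|A|.
$$
This contradicts Claim~\ref{claim:hall}.
\end{proof}

We run Phase II with these weights. By Markov's inequality, it succeeds with probability at least $1/2$.

\paragraph{Phase III.} Every step has at least $\gamma^r\eta n/2-|Y|\ge\gamma^r\eta n/4$ options. The only vertices whose images change are centres and vertices of $Y$, and each changes at most once. No centre is adjacent to another centre or to $Y$.

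Consider the exchange between $y\in Y$ and a centre $x$. The neighbours of $x$ never move, and their images are adjacent to the new image $\psi(y)$ of $x$. The new image $\psi(x)$ of $y$ is adjacent to the final images of all neighbours of $y$ which lie outside $Y$ or were treated earlier. Every edge of $H$ is therefore mapped to an edge of $G$, and the images of $S_0$ are unchanged.

\paragraph{Vertex-spread.} In each step of Phases I and II, the current vertex is sent to any given host with conditional probability at most $\max\{1/\gamma,\Lambda\}/n$. Conditioning on the two successes multiplies probabilities by at most $4$. The bijection on $Y$ is $e/(4\xi n)$-vertex-spread.

Now prescribe the images of $k$ vertices outside $S_0$, and sum over the $2^k$ possibilities for which of them lie in $Y$. This shows that $\psi$ is $O(1/n)$-vertex-spread on $V(H)\setminus S_0$. By Lemma~\ref{lem:switch} with $B=4/(\gamma^r\eta)$, so is the output.
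\end{proof}

\section{Graphs close to a clique factor}

If $H$ consists almost entirely of copies of $K_r$, then \eqref{eq:BEC} leaves no room for the argument above. In this case we modify a random $K_r$-factor, given by the following theorem of Pham, Sah, Sawhney and Simkin \cite[Section 4]{PSSS}.

\begin{thm}\label{thm:PSSS}
For every $r\ge3$ there exists $C_0$ with the following property. Let $n$ be a sufficiently large multiple of $r$, and let $G$ be an $n$-vertex graph with $\delta(G)\ge(1-1/r)n$. Then there is a random $K_r$-factor $\cK$ of $G$ such that
$$
    \Pr[\cS\subseteq\cK]\le(C_0/n^{r-1})^{|\cS|}
$$
for every set $\cS$ of $r$-cliques.
\end{thm}

Every copy of $K_r$ in $H$ is a component. Let $H_0$ be the union of all other components of $H$.

\begin{lem}\label{lem:cliques}
For every $\Delta\ge2$ there exists $\eps>0$ such that Theorem~\ref{thm:main} holds for all $H$ with $v(H_0)\le\eps n$.
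\end{lem}
\begin{proof}
Write $n=rm+i$ with $0\le i<r$.

\paragraph{A spread partition into cliques.} We first find a random clique $Q$ of size $i$ and a random $K_r$-factor $\cK$ of $G-Q$ such that, for some $C_1=C_1(r)$,
\begin{equation}\label{eq:partition}
    \Pr[T\subseteq Q\text{ and }\cS\subseteq\cK]\le(C_1/n)^{|T|}(C_1/n^{r-1})^{|\cS|}
\end{equation}
for every set $T$ of hosts and every set $\cS$ of $r$-cliques.

If $i\le r-2$, then $|\Nb(v)|\le m$ for all $v$. Choose the vertices of $Q$ one by one, each uniformly among the at least $n/(2r)$ common neighbours of the previous ones. Then apply Theorem~\ref{thm:PSSS} to $G-Q$.

If $i=r-1$, then $|\Nb(v)|\le m+1$ for all $v$. Add a vertex $v^*$ adjacent to all hosts, apply Theorem~\ref{thm:PSSS} to the new graph, and let $Q\cup\{v^*\}$ be the clique of the factor containing $v^*$. At most $n^{r-1-|T|}$ cliques contain $T\cup\{v^*\}$, which gives \eqref{eq:partition}.

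\paragraph{Finding cliques that can be exchanged.} Put $\theta=1/(10r^3)$. Choose $\sigma\ll\theta,1/C_1$, and let $\alpha=\sigma\theta$. By \eqref{eq:partition}, any fixed family of at most $\sigma n^r$ cliques has at least $\theta n$ members in $\cK$ with probability at most
\begin{equation}\label{eq:rare}
    (eC_1\sigma/\theta)^{\theta n}\le4^{-n}.
\end{equation}

Choose $\eps_0\ll\sigma$. By Szemer\'edi's regularity lemma (see \cite{KS}), we can split $V(G)$ into $\ell$ \emph{clusters} of sizes differing by at most one, so that all but $\eps_0\ell^2$ pairs of clusters are $\eps_0$-regular. Here $1/\eps_0\le\ell\le\ell_0$, where $\ell_0$ depends only on $\eps_0$. Finally choose $\eps\ll1/\ell_0$. Write $V(u)$ for the cluster containing $u$.

Call an edge of $G$ \emph{bad} unless it lies in an $\eps_0$-regular pair of distinct clusters of density at least $\sigma/2$. There are at most $\sigma n^2$ bad edges, so at most $\sigma n^r$ cliques of size $r$ contain one.

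For $U\subseteq V(G)$, call an $r$-clique $K$ \emph{$U$-rigid} if some $u\in K\cap U$ satisfies
$$
    |N^*(K\setminus\{u\})\cap U\cap V(u)|\le\sigma|V(u)|.
$$
The vertex $u$ itself belongs to the set on the left. So for each choice of $K\setminus\{u\}$ there are at most $\sigma n$ choices of $u$, and at most $\sigma n^r$ cliques are $U$-rigid. By \eqref{eq:rare} and a union bound, the following holds with high probability:
\begin{itemize}
    \item fewer than $\theta n$ members of $\cK$ contain a bad edge, and
    \item for every $U\subseteq V(G)$, fewer than $\theta n$ members of $\cK$ are $U$-rigid.
\end{itemize}
We condition on this event.

For $u\notin Q$, let $K(u)$ be the member of $\cK$ containing $u$. A host $w$ can \emph{replace} $u$ if $w\in N^*(K(u)\setminus\{u\})$. Let $P(w)$ be the set of those $u\in V(w)\setminus Q$ which $w$ can replace. Call $w$ \emph{poor} if $|P(w)|<\alpha|V(w)|$.

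\begin{claim}
At most $(r+2)\theta n$ hosts are poor.
\end{claim}
\begin{proof}
Let $U$ be the set of poor hosts. In a cluster $V$ there are at most $\alpha|V|^2$ pairs $(w,u)$ with $w\in U\cap V$ and $u\in P(w)$. So at most $\alpha|V|/\sigma=\theta|V|$ hosts of $V$ can be replaced by more than $\sigma|V|$ hosts of $U\cap V$. Every other host of $U\setminus Q$ lies in a $U$-rigid member of $\cK$. Hence $|U|\le\theta n+r\theta n+r\le(r+2)\theta n$.
\end{proof}

Each vertex of $Q$ has at most $m$ non-neighbours outside $Q$. So at most $im/(i+1)$ members of $\cK$ have more than $i$ vertices outside $N^*(Q)$. Of the remaining members, at least
$$
    m/r-(r+3)\theta n\ge n/(2r^2)
$$
contain no bad edge and no poor host. List the vertices of each of these as $w_1,\ldots,w_r$, with $w_{i+1},\ldots,w_r\in N^*(Q)$. By the pigeonhole principle, there are clusters $V_1,\ldots,V_r$ and a family $\cK^*$ of at least $n/(2r^2\ell_0^r)$ of these cliques, all with $w_a\in V_a$ for every $a\in[r]$. The clusters $V_1,\ldots,V_r$ are distinct, and every two of them form an $\eps_0$-regular pair of density at least $\sigma/2$.

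\paragraph{A spread bijection.} Write $v(H_0)=rt+i$. By the Hajnal--Szemer\'edi theorem \cite{HS}, $H_0$ has a proper colouring $\chi$ in which the colours $1,\ldots,i$ are used $t+1$ times each, and the colours $i+1,\ldots,r$ are used $t$ times each. Take one copy of $K_r$ in $H$ and split its vertex set as $B'\cup B''$, with $|B'|=i$. Give the vertices of $B''$ the colours $i+1,\ldots,r$.

Partition $V(H_0)\cup B''$ into $t+1$ \emph{special blocks}, each containing every colour once, so that $B''$ lies in a single block. The other copies of $K_r$ in $H$ are the \emph{ordinary blocks}. There are $m$ blocks in total. Define a bijection $\psi\colon V(H)\to V(G)$ as follows.
\begin{itemize}
    \item Map $B'$ onto $Q$.
    \item Assign distinct members of $\cK^*$ to the special blocks uniformly at random. In each special block, map the vertex of colour $a$ to the host in $V_a$.
    \item Assign the remaining members of $\cK$ to the ordinary blocks by a uniformly random bijection, and map each block onto its clique arbitrarily.
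\end{itemize}
Then $\psi$ maps every copy of $K_r$ in $H$, including $B'\cup B''$, onto a clique.

To see that $\psi$ is spread, prescribe the images of $k_0$ vertices of $B'$, and of $k_1,\ldots,k_j\ge1$ vertices in $j$ different blocks. There are at most $n^{r-k_l}$ possibilities for the clique assigned to the $l$-th of these blocks. Since $t+1\le|\cK^*|/2$, given $Q$ and $\cK$ the $j$ blocks receive specified cliques with probability at most $(C_2/n)^j$, where $C_2=C_2(r)$. By \eqref{eq:partition}, the prescribed images occur with probability at most
$$
    2\,(C_1/n)^{k_0}\prod_{l=1}^j\Big(n^{r-k_l}\cdot\frac{C_1}{n^{r-1}}\cdot\frac{C_2}n\Big)\le\big(O(1)/n\big)^{k_0+k_1+\cdots+k_j}.
$$

\paragraph{Embedding $H_0$ by switchings.} Each $x\in V(H_0)$ starts with the candidate set $D(x)=P(\psi(x))\subseteq V_{\chi(x)}$, which has size at least $\alpha|V_{\chi(x)}|$. Go through the vertices of $H_0$ in any order. For the current vertex $x$, choose uniformly at random a host $u\in D(x)$ such that
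\begin{itemize}
    \item $|N_G(u)\cap D(y)|\ge(\sigma/4)|D(y)|$ for every later neighbour $y$ of $x$, and
    \item $K(u)$ is assigned to an ordinary block and contains none of the hosts chosen in earlier steps.
\end{itemize}
Exchange the images of $x$ and $\psi^{-1}(u)$, and replace $D(y)$ by $D(y)\cap N_G(u)$ for every later neighbour $y$ of $x$.

Every candidate set always contains at least an $\alpha(\sigma/4)^\Delta$-proportion of its cluster, and this is much larger than $\eps_0$. By regularity, the first condition excludes at most $\Delta\eps_0|V_{\chi(x)}|$ hosts. The second excludes at most $2r\eps n+r$ hosts. Each step therefore has at least $\alpha(\sigma/4)^\Delta n/(4\ell_0)$ options.

The final map embeds $H_0$, by the way the candidate sets are updated. Each ordinary block is altered at most once, and its image remains a clique because $\psi(x)$ can replace $u$. The image of $B'\cup B''$ does not change. We have thus embedded $H$, and the embedding is $O(1/n)$-vertex-spread by Lemma~\ref{lem:switch}.
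\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Add edges to $H$ for as long as the maximum degree stays at most $\Delta$. Afterwards the vertices of degree less than $\Delta$ are pairwise adjacent, so there are at most $\Delta$ of them. Every other vertex of $H_0$ is flexible.

Let $\eps$ be given by Lemma~\ref{lem:cliques}. If $v(H_0)\le\eps n$, we apply that lemma. Otherwise $H$ has at least $\eps n/2$ flexible vertices. Then case (b) of Lemma~\ref{lem:spread} applies, with $\eps/2$ in place of $\eps$ and with $S_0=\emptyset$, because $(n+1)/r\le(1/r+\gamma)n$ for large $n$.
\end{proof}

\section{An application to random subgraphs}

A random subset $A$ of a finite set $\Omega$ is \emph{$q$-spread} if $\Pr[T\subseteq A]\le q^{|T|}$ for every $T\subseteq\Omega$. We need the theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}.

\begin{thm}\label{thm:FKNP}
There is an absolute constant $\kappa$ with the following property. Let $A\subseteq\Omega$ be $q$-spread, and suppose that always $|A|\le\ell$. Keep each element of $\Omega$ independently with probability $\min\{1,\kappa q\log\ell\}$. Then the kept set contains a possible value of $A$ with probability tending to $1$ as $\ell\to\infty$.
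\end{thm}

To obtain the right power of the logarithm, we follow \cite{PSSS} in using a coupling due to Riordan \cite{Riordan} for $r\ge4$ and to Heckel \cite{Heckel} for $r=3$.

\begin{thm}\label{thm:coupling}
Let $r\ge3$ and $p\le n^{-2/r+o(1)}$. Then $G(n,p)$ can be coupled with the binomial random $r$-uniform hypergraph of density $\frac12p^{\binom r2}$ so that, with high probability, every hyperedge is a clique of $G(n,p)$.
\end{thm}

The passage from vertex-spread to edge-spread below is the standard one (see Kelly, M\"uyesser and Pokrovskiy \cite{KMP}).

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Let $\phi$ be the $(C/n)$-vertex-spread embedding from Theorem~\ref{thm:main}. For (ii), let $H'=H$ and $\mu=m_1(H)$. For (i), let $H'=H_0$ and $\mu=r/2-1/(2r)$.

In both cases every subgraph of $H'$ on $v\ge2$ vertices has at most $\mu(v-1)$ edges. For (i) this follows from the bound $\binom v2$ when $v<r$, the bound $\binom r2-1$ when $v=r$, and the bound $\Delta v/2$ when $v>r$.

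Let $\Omega$ consist of the edges and the $r$-cliques of $G$. Let $A\subseteq\Omega$ consist of the images of the edges of $H'$, together with the images of the components of $H$ outside $H'$. Fix a set $E$ of edges, forming a graph with $v$ non-isolated vertices and $c$ components, and a set $\cS$ of $r$-cliques. If $E\cup\cS\subseteq A$ is possible, then $|E|\le\mu(v-c)$, and the members of $\cS$ are disjoint from each other and from the edges of $E$.

There are at most $n^c\Delta^{v-c}(r!\,n)^{|\cS|}$ choices for the preimages of the $v+r|\cS|$ hosts involved. Using $c\le v-c$, we get
$$
    \Pr[E\cup\cS\subseteq A]\le\Big(\frac{C^2\Delta}n\Big)^{v-c}\Big(\frac{r!\,C^r}{n^{r-1}}\Big)^{|\cS|}\le q_2^{|E|}q_r^{|\cS|},
$$
where $q_2=(C^2\Delta/n)^{1/\mu}$ and $q_r=r!\,C^r/n^{r-1}$. In case (ii) the set $A$ contains only edges, and Theorem~\ref{thm:FKNP} with $\ell=n^2$ finishes the proof.

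In case (i), replace each edge in $\Omega$ by $\lceil q_2/q_r\rceil\le2q_2/q_r$ copies, and replace each edge in $A$ by an independent uniformly chosen copy. The new random set is $q_r$-spread, and we apply Theorem~\ref{thm:FKNP} to it with $\ell=n^2$. It follows that, with high probability, there is an embedding of $H$ into $G$ which maps
\begin{itemize}
    \item the edges of $H_0$ into $G_{p_1}$, where $p_1=4\kappa q_2\log n$, and
    \item the copies of $K_r$ onto edges of an independent random $r$-uniform hypergraph of density $2\kappa q_r\log n$.
\end{itemize}
Let $p_2=(4\kappa q_r\log n)^{1/\binom r2}$. By Theorem~\ref{thm:coupling}, we may assume that all these hyperedges are cliques of a copy of $G(n,p_2)$ which is independent of $G_{p_1}$. The hyperedges used by the embedding are also cliques of $G$, and so they are cliques of $G\cap G(n,p_2)=G_{p_2}$. Thus $G_{p_1+p_2}$ contains $H$ with high probability. Finally,
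$$
    p_2=O\big(n^{-2/(\Delta+1)}(\log n)^{2/(\Delta(\Delta+1))}\big),
$$
and $p_1=o(p_2)$ because $\mu<r/2$.
\end{proof}

\end{document}
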